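\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ut}{e^{it\Delta}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\lo}{\lesssim_\omega}

\title{Almost Sure Scattering of the Energy-Critical NLS in $d>6$ below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

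\begin{abstract}
We consider the defocusing energy-critical nonlinear Schr\"odinger equation in dimensions $d>6$ with large Gaussian data of negative Sobolev regularity. For the Wiener randomisation of a compactly supported distribution with Fourier transform $O(\jb{\xi}^{-s-d/2})$, we prove almost sure global well-posedness and scattering whenever $s>-\frac{d-2}{d+2}$. This threshold is sharp: at and below it there are data of this type which almost surely admit no distributional solution on any time interval. We also treat all compactly supported radial data in $H^s$ with $s>-\frac{d-3}{d+2}$, and all compactly supported data in this range after an angular randomisation. The nonlinearity is not twice differentiable, so multilinear expansions are unavailable. We replace them by Gaussian concentration for the nonlinear solution itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

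This paper concerns the Cauchy problem for the defocusing energy-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
(i\partial_t+\Delta)u=g(u):=u|u|^{\frac4{d-2}}\\
u(0)=u_0
\end{cases}
\end{equation}
on $\R^d$ with $d>6$. We write $p=\frac{d+2}{d-2}$ for the degree of $g$, so that $1<p<2$. The scaling $u\mapsto\lambda^{\frac{d-2}2}u(\lambda^2t,\lambda x)$ preserves both the equation and the $\dot H^1$ norm. Visan \cite{V} proved that all data in $\dot H^1$ give global solutions which scatter, whereas the problem is ill-posed in $H^s$ for $s<1$ \cite{CCT}.

Following Bourgain \cite{B} and Burq--Tzvetkov \cite{BT}, one asks how far below $s=1$ the global theory extends for random data. Our goal is to answer this question for spatially localised Gaussian data. The answer is that it extends exactly to the negative regularity $s=-\frac1p$.

In dimension 4, almost sure scattering was obtained for the Wiener randomisation of radial data by Killip--Murphy--Visan \cite{KMV} for $s>\frac56$, and by Dodson--L\"uhrmann--Mendelson \cite{DLM} for $s>\frac12$. Spitz \cite{Sp} removed the radial assumption by also randomising in physical space and in the angular variable. Shen--Soffer--Wu \cite{SSW} reached all regularities in $d=3,4$ with a randomisation on cubes that shrink at high frequency. For non-algebraic powers, Oh--Okamoto--Pocovnicu \cite{OOP} proved almost sure global well-posedness in $d=5,6$. Marsden \cite{M} proved almost sure scattering in $d>6$, for the randomisation of \cite{Sp} and
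\[
s>\max\Big\{\frac{4d-1}{3(2d-1)},\ \frac{d^2+6d-4}{(2d-1)(d+2)}\Big\}>\frac23 .
\]
Recently Luo \cite{Luo} developed a local theory for non-algebraic powers on tori, slightly below the scaling regularity.

More is known for polynomial nonlinearities. The lens transform gives scattering for localised random data, including data of negative regularity for the cubic equation, see Poiret--Robert--Thomann \cite{PRT} and Burq--Koch--Visciglia--Tzvetkov \cite{BKVT}. On tori, the random tensor theory of Deng--Nahmod--Yue \cite{DNY} gives a local theory for odd powers in the probabilistically subcritical range. In all results on non-algebraic powers that we know of, including the one-dimensional theory of \cite{BTh}, the data are functions.

The difficulty in high dimensions is the following. Write $u=F+v$, where $F$ is the free evolution of the data. The arguments of \cite{KMV,DLM,Sp,OOP,M} place $v$ at the critical regularity, where deterministic theory applies. Near our threshold $v$ is barely in $L^2$, a full derivative short of this. For a polynomial nonlinearity one would expand $v$ in Wiener chaoses, but $g$ is not even $C^2$. We therefore prove directly that the nonlinear solution is too random to concentrate.

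\subsection{Main Result}
The randomisations below are defined in Section \ref{sec:rand}.

\begin{theorem}\label{thm:main}
Let $d>6$, and let $f$ be a compactly supported distribution satisfying one of the following conditions:
\begin{enumerate}
\item[(i)] $|\hat f(\xi)|\lesssim\jb{\xi}^{-s-\frac d2}$ for some $s>-\frac{d-2}{d+2}$;
\item[(ii)] $f$ is radial and $f\in H^s(\R^d)$ for some $s>-\frac{d-3}{d+2}$.
\end{enumerate}
Let $u_0=f^\omega$ be the Wiener randomisation of $f$, and let $F=\Ut u_0$. Then the following hold almost surely.
\begin{enumerate}
\item[(a)] Equation \eqref{NLS} has a global solution
\[
u\in F+C\big(\R;L^2\cap L^{\frac{2d}{d-2}}(\R^d)\big),
\]
which is unique in this class on every interval containing $0$.
\item[(b)] There exist $u_\pm$ with $\jb{x}(u_\pm-u_0)\in L^2$ such that
\[
\lim_{t\to\pm\infty}\big\|\jb{x}\big(e^{-it\Delta}u(t)-u_\pm\big)\big\|_{L^2}=0 .
\]
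\item[(c)] Let $u_n$ and $F_n$ be the nonlinear and free evolutions of the Schwartz data obtained by truncating the series for $u_0$ to $|k|\le n$. Then $u_n-F_n\to u-F$ in $L^\infty(\R;L^2)$ as $n\to\infty$ through powers of $2$.
\end{enumerate}
The same conclusions hold for every compactly supported $f\in H^s(\R^d)$ with $s>-\frac{d-3}{d+2}$, provided $f$ is first randomised in the angular variable.
\end{theorem}

There is no smallness assumption and no renormalisation. The threshold in (i) cannot be lowered, even for local existence of weak solutions. We call $u\in L^p_{\mathrm{loc}}([0,T)\times\R^d)$ a \emph{distributional solution} of \eqref{NLS} if
\begin{equation}\label{weak}
\int_0^T\!\!\int_{\R^d}u\,\overline{(i\partial_t+\Delta)\Psi}-g(u)\overline\Psi\,dx\,dt=i\langle u_0,\Psi(0)\rangle
\end{equation}
for all $\Psi\in C_c^\infty([0,T)\times\R^d)$.

\begin{theorem}\label{thm:sharp}
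Let $d>6$ and $s\le-\frac{d-2}{d+2}$. Let $f$ be compactly supported with $|\hat f(\xi)|\sim\jb{\xi}^{-s-\frac d2}$. Then, almost surely, \eqref{NLS} with $u_0=f^\omega$ has no distributional solution on $[0,T)$ for any $T>0$.
\end{theorem}

\begin{remark}
Such $f$ exist for every $s$: take $\hat f=\hat\chi*\jb{\cdot}^{-s-d/2}$ with $0\ne\chi\in C_c^\infty$ and $\hat\chi\ge0$. The solutions of Theorem \ref{thm:main} are distributional solutions, so for this family the two theorems give a complete dichotomy. For $s<0$ these data almost surely have infinite mass, as follows from \eqref{Zlower} below. Both theorems also hold, with the same proofs, for the cut-off fractional Gaussian fields $\chi(x)\sum_kX_k\jb{k}^{-s-d/2}e^{ik\cdot x}$. The case $s=0$ is the log-correlated field.
\end{remark}

\begin{remark}
We point out what is not proved here. Spatial localisation is essential to our global argument, so Theorem \ref{thm:main} does not contain the result of \cite{M} for non-localised data. We do not know whether the threshold in (ii) is optimal. Finally, Theorem \ref{thm:sharp} does not exclude generalised solutions whose nonlinear term is only an improper integral at $t=0$. The probabilistic scaling of \cite{DNY} suggests that these might exist for $s>-\frac1{p-1}$.
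\end{remark}

We now describe the argument and the organisation of the paper. After the preliminaries in Section \ref{sec:prelim}, we prove local well-posedness in Section \ref{sec:local}. Formally $|F(t)|\approx t^{s}$ on the unit ball for $s<0$, so $g(F)$ is integrable at $t=0$ exactly when $s>-\frac1p$. In this range the equation can be solved in $L^2$, provided the potential $|v|^{p-1}$ is small in $L^\infty_tL^{d/2}_x$. The whole problem is thus to bound $v$ in $L^\infty_tL^{2d/(d-2)}_x$, which we do by a bootstrap based on two observations.

The first is that multiplying the Gaussian coefficients above frequency $K$ by $e^{ik\cdot z}$ preserves their law, and almost translates that part of the data by $z$. As a result, the average of $v$ over $z$ has almost $p$ derivatives at scale $K^{-1}$, however rough $v$ is. The second is that the solution depends on the data in a Lipschitz manner in $L^2$, and each coefficient at frequency $K$ carries very little mass. Gaussian concentration then shows that the averages at two consecutive scales are close pointwise. Interpolating the two bounds gives the required estimate. The exponents in the interpolation work precisely when $d>6$.

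In Section \ref{sec:energy} we bound the pseudoconformal energy of $v$. In Section \ref{sec:scatter} we deduce scattering from \cite{V} and the stability theory of Tao--Visan \cite{TV}. These two sections follow the scheme of \cite{KMV,DLM,M}, carried out after a pseudoconformal change of variables in the spirit of \cite{PRT,BKVT}. Section \ref{sec:free} contains the linear probabilistic estimates, and Section \ref{sec:sharp} the proof of Theorem \ref{thm:sharp}.

Concentration inequalities have been used in place of diagrammatic expansions in stochastic homogenisation and for singular stochastic PDE, see for example \cite{LOTT}. The $L^2$ Lipschitz estimate is classical, see \cite{Caz,TV}. To our knowledge their combination with the averaging above is new.

\subsection{Randomisation Procedure}\label{sec:rand}
Let $(X_k)_{k\in\Z^d}$ be independent standard complex Gaussians, and fix $\psi\in C_c^\infty(\R^d)$ with $\sum_k\psi(\xi-k)=1$. The Wiener randomisation \cite{LM,BOP} of $f$ is
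\[
f^\omega=\sum_{k\in\Z^d}X_k(\omega)\,\psi(D-k)f .
\]
For the angular randomisation \cite{BK}, fix an orthonormal basis $(b_j)$ of $L^2(S^{d-1})$ consisting of spherical harmonics, with $\sup_j\|b_j\|_{L^q}<\infty$ for each $q<\infty$. Such a basis exists by \cite{BL}. We multiply the terms of the expansion $f=\sum_jf_j(|x|)b_j(x/|x|)$ by independent random signs, which are independent of $(X_k)$.

It is convenient to treat all cases at once. Let $\Lambda_1=\{k\in\Z^d:|k|\le1\}$, and let $\Lambda_K=\{k\in\Z^d:K/2<|k|\le K\}$ for dyadic $K\ge2$. We consider data
\begin{equation}\label{data}
u_0(x)=\sum_{k\in\Z^d}X_k\,c_k\,e^{ik\cdot x}\phi_k(x),\qquad(\phi_k)\text{ bounded in }\cS(\R^d),
\end{equation}
where the numbers $c_k\ge0$ satisfy
\begin{equation}\label{H}
\sum_{k\in\Lambda_K,\ |k-\xi|\le R}c_k^2\lesssim K^{2\sigma_0}\min\{1,R/K\}^m
\end{equation}
for all $K$, all $\xi\in\R^d$ and all $R\ge1$. Here $-\sigma_0$ is the regularity of the data, and $m$ is the dimension of the set over which the spectrum is spread. Taking $R=1$ gives
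\begin{equation}\label{light}
c_k\lesssim K^{\sigma_0-\frac m2},\qquad k\in\Lambda_K .
\end{equation}

\begin{theorem}\label{thm:gen}
Let $d>6$, $\frac{d+2}2<m\le d$ and $0<\sigma_0<\frac{m-2}{d+2}$. Then conclusions \textup{(a)--(c)} of Theorem \ref{thm:main} hold almost surely for the data \eqref{data}--\eqref{H}.
\end{theorem}

Theorem \ref{thm:main} corresponds to $m=d$, to $m=d-1$, and to $m$ slightly smaller than $d-1$. This is checked in Appendix \ref{app}. The class \eqref{data}--\eqref{H} is invariant under complex conjugation, so we only consider $t\ge0$.

\subsection{Truncation and Rotation of the Data}
For a finitely supported sequence $a=(a_k)$ set
\[
F[a]=\Ut\sum_ka_kc_ke^{ik\cdot x}\phi_k .
\]
Let $u[a]$ be the global solution of \eqref{NLS} with the Schwartz data $F[a](0)$, and let $v[a]=u[a]-F[a]$. For dyadic $n$, let $\pi_n$ denote truncation to $|k|\le n$.

Let $\T^d=(\R/2\pi\Z)^d$ with its normalised measure. A sequence $y=(y_K)$ in $\T^d$, indexed by dyadic $K$, acts on coefficients by
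\[
(y\cdot a)_k=e^{ik\cdot y_K}a_k,\qquad k\in\Lambda_K .
\]
This action preserves the law of $X=(X_k)$. We shall estimate simultaneously all the solutions with coefficients in the random compact set
\[
\cO_n=\{\pi_{n'}(y\cdot X):n'\le n,\ y\text{ arbitrary}\},
\]
and we put $\cO=\bigcup_n\cO_n$.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write
\[
\kappa=p-1=\frac4{d-2},\qquad 2^*=\frac{2d}{d-2},\qquad 2_*=\frac{2d}{d+2},
\]
\[
\cL=i\partial_t+\Delta,\qquad J=x+2it\nabla=\Ut x\,e^{-it\Delta}.
\]
The letters $K,L,N,n$ denote powers of $2$ that are at least $1$. The operators $P_N$ and $P_{\le N}$ are Littlewood--Paley projections with radial symbols. Constants in $\lesssim$ are deterministic. Those in $\lo$ may also depend on $\omega$, but never on $n$ or on the element of $\cO$ under consideration.

On a time interval $I$ we use the spaces
\[
S=L^\infty_tL^2_x\cap L^2_tL^{2^*}_x,\qquad S'=L^1_tL^2_x+L^2_tL^{2_*}_x,\qquad Z=L^{\frac{2(d+2)}{d-2}}_{t,x}.
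\]
We also set $\|H\|_*=\|H\|_{L^{2p}}+\|H\|_{L^\infty}$.

\subsection{Properties of the Nonlinearity}
Since $0<\kappa<1$, we have $|Dg(z)|\lesssim|z|^\kappa$ and $|Dg(z)-Dg(z')|\lesssim|z-z'|^\kappa$. Hence
\begin{align}
|g(z)-g(z')|&\lesssim(|z|^\kappa+|z'|^\kappa)|z-z'|,\label{g1}\\
|g(z_+)-2g(z)+g(z_-)|&\lesssim|z|^\kappa|z_+-2z+z_-|+|z_+-z|^p+|z_--z|^p .\label{g2}
\end{align}
Gauge invariance and the identity $J=2ite^{i|x|^2/4t}\nabla e^{-i|x|^2/4t}$ give
\begin{equation}\label{g3}
|Jg(u)|\lesssim|u|^\kappa|Ju| .
\end{equation}

\subsection{Deterministic Estimates}
The Strichartz estimates \cite{KT} state that $\|h\|_S\lesssim\|h(t_0)\|_2+\|\cL h\|_{S'}$, and that $h\in C_tL^2_x$ when the right side is finite. By H\"older's inequality,
\begin{equation}\label{pot}
\|Vh\|_{S'}\lesssim\min\Big\{\|V\|_{L^1_tL^\infty_x},\ \|V\|_{L^\infty_tL^{d/2}_x},\ \|V\|_{L^{(d+2)/2}_{t,x}}\Big\}\|h\|_S .
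\end{equation}
Since $2p\le\frac2{1-\kappa}<\infty$, H\"older's inequality also gives
\begin{equation}\label{mixed}
\big\||F+v|^\kappa H\big\|_2\lesssim\big(\|F\|_{2p}^\kappa+\|v\|_2^\kappa\big)\|H\|_* .
\end{equation}
The Gram matrix of the functions $e^{ik\cdot x}\phi_k$ decays rapidly away from the diagonal, so
\begin{equation}\label{orth}
\Big\|\sum_ka_ke^{ik\cdot x}\phi_k\Big\|_2\lesssim|a|_{\ell^2}.
\end{equation}

We use the finite-energy theory in the following form.

\begin{theorem}[{Visan \cite{V}, Tao--Visan \cite[Theorem 1.4]{TV}}]\label{thm:VTV}
\leavevmode
\begin{enumerate}
\item If $\|u_0\|_{\dot H^1}\le E$, then \eqref{NLS} has a unique global solution in $C_t\dot H^1_x$, and $\|u\|_{Z(\R)}\le M(E)$. The solution depends continuously on $u_0$ in $C(I;\dot H^1)$ for compact $I$.
\item For all $E,M$ there is $\delta>0$ with the following property. Suppose that on a compact interval $I$
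\[
\|U\|_{L^\infty_t\dot H^1_x}\le E,\qquad\|U\|_Z\le M,\qquad\|\nabla(\cL U-g(U))\|_{L^2_tL^{2_*}_x}\le\delta .
\]
Then the solution $u$ which agrees with $U$ at some time of $I$ satisfies $\|u-U\|_{Z(I)}\le\frac12$.
\end{enumerate}
\end{theorem}

By (1), \eqref{g1} and \eqref{pot}, the solution map is Lipschitz from $L^2$ to $S(\R)$ on bounded subsets of $H^1$. Applying this to translates and Galilean boosts shows that $u[a]$, $\nabla u[a]$ and $Ju[a]$ all belong to $S(\R)\cap C_tL^2_x$. In particular, the norms that we absorb below are finite.

\subsection{Gaussian Concentration}
\begin{lemma}\label{lem:conc}
Let $X$ be a standard Gaussian vector in $\C^D$ and let $\mathcal R$ be unitary. Let $\mathcal G\subset\C^D$ be a Borel set, and let $\Phi:\mathcal G\to\C$ be $\ell$-Lipschitz. Then for all $\varrho>0$,
\[
\PP\big(X\in\mathcal G,\ \mathcal RX\in\mathcal G,\ |\Phi(X)-\Phi(\mathcal RX)|>\ell\varrho\big)\le Ce^{-c\varrho^2},
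\]
where $C,c>0$ are absolute constants.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is real. Extend it to $\C^D$ by $\tilde\Phi(x)=\inf_{x'\in\mathcal G}(\Phi(x')+\ell|x-x'|)$, which is again $\ell$-Lipschitz. The Gaussian concentration inequality \cite{Led} states that $\PP(|\tilde\Phi(X)-\EE\tilde\Phi(X)|>\ell\varrho)\le2e^{-c\varrho^2}$. Since $\tilde\Phi(\mathcal RX)$ has the same law as $\tilde\Phi(X)$, the lemma follows.
\end{proof}

No lower bound on the measure of $\mathcal G$ is required. This is what allows us to use the lemma inside a bootstrap argument.

\section{Local Well-Posedness}\label{sec:local}

Throughout Sections \ref{sec:local}--\ref{sec:scatter} we assume the hypotheses of Theorem \ref{thm:gen}. The condition $\sigma_0<\frac{m-2}{d+2}$ is equivalent to $1-p\sigma_0>\frac{d-m}{d-2}$. We may therefore fix $\epsilon>0$ such that
\begin{equation}\label{param}
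\sigma:=\sigma_0+2\epsilon,\qquad\nu:=1-p\sigma-\epsilon>\frac{d-m}{d-2}.
\end{equation}
Then $0<\nu<1$ and $\sigma<\frac md$. Since $d>6$ we have $\frac{d-2}{d-4}<p$, and we fix
\begin{equation}\label{r}
\frac{d-2}{d-4}<r<p .
\end{equation}
Finally, let $\theta=m(\frac12-\frac1{2p})=\frac{2m}{d+2}>1$.

The aim of this section is the following result.

\begin{theorem}\label{thm:local}
Almost surely there is $T>0$ such that, for all $a\in\cO$,
\[
\|v[a](t)\|_{2^*}\lo t^{\epsilon/2}\quad(0\le t\le T),\qquad\|v[a]\|_{S([0,T])}+\|Jv[a]\|_{S([0,T])}\lo1 .
\]
Moreover, $v_n:=v[\pi_nX]$ is a Cauchy sequence in $S([0,T])$.
\end{theorem}

\subsection{Linear and Nonlinear Estimates}
We use the following bounds on the forcing term, which are proved in Section \ref{sec:free}.

\begin{proposition}\label{prop:free}
Assume \eqref{H} with any $\sigma_0>0$ and $0<m\le d$. Let $(\phi_k)$ be any bounded family in $\cS$, let $\epsilon>0$, and set
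\[
G_K^z=\Ut\sum_{k\in\Lambda_K}e^{ik\cdot z}X_kc_ke^{ik\cdot x}\phi_k,\qquad z\in\T^d .
\]
Almost surely $|X_k|\lo\jb k^\epsilon$ and, uniformly in $K$ and $z$,
\begin{align}
\|G_K^z(t)\|_q&\lo K^{\sigma_0+\epsilon}\jb{Kt}^{-m(\frac12-\frac1q)},&&0\le t\le1,\quad2\le q\le\infty,\label{free1}\\
\|G_K^z(t)\|_\infty&\lesssim_{\omega,T}K^{\sigma_0+\epsilon-\frac m2}\,t^{-\frac d2},&&t\ge T>0 .\label{free2}
\end{align}
\end{proposition}

We apply this to the finitely many families
\[
\partial^\alpha\phi_k,\qquad x_j\phi_k,\qquad K^{-|\alpha|}(\partial+ik)^\alpha\phi_k\quad(k\in\Lambda_K),
\]
where $|\alpha|\le2$. Summing \eqref{free1} over $K$, and using $0<\sigma-\epsilon<\frac md$, we obtain
\begin{equation}\label{Fsum}
\|F[a](t)\|_q+\|JF[a](t)\|_q\lo t^{\epsilon-\sigma},\qquad a\in\cO,\quad0<t\le1,\quad2^*\le q\le\infty .
\end{equation}
In the norm $\|\cdot\|_*$, the bound \eqref{free1} is at most $K^\sigma\jb{Kt}^{-\theta}$. Since $\theta>1$,
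\begin{equation}\label{int}
\int_0^Tt^{-\kappa\sigma}K^\sigma\jb{Kt}^{-\theta}dt\lesssim K^\sigma\min\{T,K^{-1}\}^{1-\kappa\sigma}\le T^\epsilon K^{-\nu}.
\end{equation}

Let $\eta,T_0\in(0,1)$ be small deterministic constants, to be fixed in the next two lemmas. For $T\le T_0$, we call a finitely supported sequence $a$ \emph{$T$-good} if
\[
\|F[a](t)\|_q\le t^{-\sigma}\quad(2^*\le q\le\infty),\qquad\|v[a](t)\|_{2^*}\le\eta
\]
for all $0<t\le T$. By Theorem \ref{thm:VTV}, this is a closed condition on sequences with a given finite support.

\begin{lemma}\label{lem:lip}
Let $a$ and $b$ be $T$-good. With all norms taken over $[0,T]$, we have
\begin{align}
\big\||u[a]|^\kappa h\big\|_{S'}&\lesssim(T^{1-\kappa\sigma}+\eta^\kappa)\|h\|_S,\label{L1}\\
\|v[a]\|_S&\lesssim T^{1-p\sigma},\label{L2}\\
\big\||u[a]|^\kappa H\big\|_{S'}&\lesssim\int_0^Tt^{-\kappa\sigma}\|H(t)\|_*\,dt,\label{L3}\\
\|u[a]-u[b]\|_S&\lesssim\|F[a](0)-F[b](0)\|_2 .\label{L4}
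\end{align}
If in addition $a,b\in\cO$, then
\begin{equation}\label{L5}
\|v[a]-v[b]\|_S\lo T^\epsilon\sum_{K:\ a\ne b\text{ on }\Lambda_K}K^{-\nu},\qquad\|Jv[a]\|_S\lo1 .
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{L1} follows from \eqref{pot} and $|u|^\kappa\le|F|^\kappa+|v|^\kappa$. We take $\eta$ and $T_0$ so small that terms of this form can be absorbed in the Strichartz estimates below.

For \eqref{L2}, use $|g(u)|\lesssim|F|^p+|v|^\kappa|v|$ and $\||F|^p\|_2\le t^{-p\sigma}$. Then \eqref{L3} follows from \eqref{mixed}, and \eqref{L4} follows from \eqref{g1} and \eqref{L1}.

Next, by \eqref{g1}, \eqref{L1} and \eqref{L3},
\[
\|v[a]-v[b]\|_S\lesssim\int_0^Tt^{-\kappa\sigma}\|F[a](t)-F[b](t)\|_*\,dt .
\]
Together with \eqref{free1} and \eqref{int}, this gives the first part of \eqref{L5}. The operator $J$ commutes with $\cL$, so the second part follows in the same way from \eqref{g3} and \eqref{Fsum}.
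\end{proof}

\subsection{Regularity of Averages}
Fix $K$. For $h\in\R^d$, let $a^h$ be obtained from $a$ by multiplying $a_k$ by $e^{ik\cdot h}$ for all $|k|>K$. Define
\[
\bar v_K=\int_{\T^d}v[a^z]\,dz .
\]

\begin{lemma}\label{lem:avg}
Suppose that every element of $\cO_n$ is $T$-good, and let $a\in\cO_n$. Then for all $K$ and $N$,
\[
\|P_N\bar v_K\|_{L^\infty_tL^2_x([0,T])}\lo T^\epsilon K^{-\nu}(K/N)^r .
\]
\end{lemma}

\begin{proof}
Set $F^h(t,x)=F[a^h](t,x-h)$, and define $v^h$ and $u^h$ likewise. Then $\cL v^h=g(u^h)$ and $v^h(0)=0$. The point of this definition is that the high-frequency oscillations do not move:
\[
F^h(0,x)=\sum_{|k|\le K}a_kc_ke^{ik\cdot(x-h)}\phi_k(x-h)+\sum_{|k|>K}a_kc_ke^{ik\cdot x}\phi_k(x-h).
\]
A derivative in $h$ therefore costs $L$ on a shell $\Lambda_L$ with $L\le K$, and $O(1)$ on the other shells. By \eqref{free1}, for $|\alpha|=1,2$,
\[
\|\partial_h^\alpha F^h(t)\|_*\lo K^{|\alpha|}\beta_K(t),\qquad\beta_K(t):=\sum_L\min\{1,L/K\}L^\sigma\jb{Lt}^{-\theta}.
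\]
We have $\beta_K(t)\lesssim t^{-\sigma}$. By \eqref{int} and $0<\nu<1$, we also have $\int_0^Tt^{-\kappa\sigma}\beta_K\,dt\lesssim T^\epsilon K^{-\nu}$.

For a family $w^h$ and a base point $h_0$, write
\[
\delta_hw=w^{h_0+h}-w^{h_0},\qquad\delta_h^2w=w^{h_0+h}-2w^{h_0}+w^{h_0-h}.
\]
Since $1<r<p<2$, we have, uniformly in $h_0$,
\begin{align*}
\|\delta_h^2F(t)\|_*&\lo(K|h|)^r\beta_K(t),\\
\|\delta_hF(t)\|_{2p}^p&\lo\big(K|h|\beta_K(t)\big)^rt^{-\sigma(p-r)}\lesssim(K|h|)^rt^{-\kappa\sigma}\beta_K(t).
\end{align*}
Let $\mathcal X=L^{2p}_tL^{2^*}_x$, so that $\||w|^p\|_{L^2_tL^{2_*}_x}=\|w\|_{\mathcal X}^p$. We apply the Strichartz estimate to $\cL\delta_h^2v=\delta_h^2g(u)$ and use \eqref{g2}, \eqref{L1} and \eqref{L3}. This gives
\begin{equation}\label{second}
\|\delta_h^2v\|_S\le C_\omega T^\epsilon K^{-\nu}(K|h|)^r+C\sup_{h_0}\|\delta_hv\|_{\mathcal X}^p,
\end{equation}
where $C$ is deterministic.

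Fix $h_*>0$, and let $B$ be the supremum of $(K|h|)^{-r}\|\delta_h^2v\|_S$ over all $h_0$ and all $|h|\ge h_*$. It is finite by \eqref{L2}. Interpolating between $L^2_tL^{2^*}_x$ and $L^\infty_tL^{2^*}_x$, and using that every $a^h$ is good, we get
\[
\|\delta_h^2v\|_{\mathcal X}\le\big(B(K|h|)^r\big)^{1/p}(4\eta)^{\kappa/p},\qquad|h|\ge h_* .
\]
The expression $\delta_{2h}v-2\delta_hv$ is a second difference of step $h$. Iterating this identity, as in Marchaud's inequality, and using $r<p$, we find
\[
\sup_{h_0}\|\delta_hv\|_{\mathcal X}\le\sum_{j\ge0}2^{-j-1}\sup_{h_0}\|\delta^2_{2^jh}v\|_{\mathcal X}\lesssim\big(\eta^\kappa B(K|h|)^r\big)^{1/p}.
\]
Thus \eqref{second} gives $B\le C_\omega T^\epsilon K^{-\nu}+C\eta^\kappa B$. We fix $\eta$ so that the last term can be absorbed, and let $h_*\to0$. We conclude that
\begin{equation}\label{second2}
\|\delta_h^2v\|_S\lo T^\epsilon K^{-\nu}(K|h|)^r
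\end{equation}
for all $h$ and all $a\in\cO_n$.

By translation invariance of the measure on $\T^d$,
\[
\bar v_K(t,x-h)=\int_{\T^d}v[(a^z)^h](t,x-h)\,dz .
\]
Applying \eqref{second2} to each $a^z$, we see that the second differences of $\bar v_K$ \emph{in the variable $x$} obey the same bound in $L^\infty_tL^2_x$. The kernel of $P_N$ is even and has mean zero, so the lemma follows.
\end{proof}

\subsection{Pointwise Bounds from Concentration}
Given $N\ge K$, we write $\rho=N/K$. We set $Q_N=P_N$ if $N>K$, and $Q_N=P_{\le K}$ if $N=K$. We use the norm
\[
\|w\|_{Y_\rho}=\inf\{\|w_1\|_\infty+\rho\|w_2\|_d:\ w=w_1+w_2\}.
\]

\begin{proposition}\label{prop:conc}
The following holds almost surely. Suppose that every element of $\cO_n$ is $T$-good. Let $a\in\cO_n$, and let $b$ be obtained from $a$ by multiplying $a_k$ by $e^{ik\cdot z}$ for $k\in\Lambda_K$, where $z\in\T^d$. Then, for $K\le N\le K^d$ and $t\le T$,
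\begin{equation}\label{target}
\|Q_N(v[a]-v[b])(t)\|_{Y_\rho}\lo K^{-\nu+\frac{d-m}2}\rho^{\frac d2}.
\end{equation}
\end{proposition}

\begin{proof}
The right side of \eqref{target} is at least $K^{-1}\rho^{d/2}$. By Bernstein's inequality we may therefore discard any contribution to $Q_N(v[a]-v[b])$ of size $K^{-d}$ in $L^2$. By \eqref{L2} we may also discard finitely many values of $K$. Fix an integer $A\ge\max\{3d^2,d/\nu\}$.

We call $(n',y,z,t,N)$ a configuration at scale $K$, where $0<t\le T_0$ and $K\le N\le K^d$. It determines $a=\pi_{n'}(y\cdot X)$, the rotated sequence $b$, and
\[
\Xi=Q_N(v[a]-v[b])(t).
\]
We may assume $n'\ge K$, since otherwise $\Xi=0$.

\emph{Step 1: a fixed configuration and a fixed point $x$.}
Let $\cK(t)$ be the kernel of $\Ut Q_N$. Bernstein's inequality and the dispersive estimate give
\begin{equation}\label{kernel}
\|\cK(t)\|_q\lesssim N^{d-\frac dq}\quad(q\ge2),\qquad\|\cK(t)\|_{2^*}\lesssim N^{\frac d2+1}\jb{N^2t}^{-1}.
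\end{equation}
For a $t$-good sequence $a'$, define
\[
\Gamma[a'](x)=1+\int_0^t\big\||u[a'](t')|^\kappa\,\cK(t-t',x-\cdot)\big\|_2\,dt' .
\]
By \eqref{mixed} and \eqref{L2}, $1\le\Gamma[a']\lesssim N^d$.

Suppose that $a'$ and $b'$ are $t$-good and agree outside $\Lambda_K$. By \eqref{L4}, \eqref{orth} and \eqref{light},
\[
\|u[a']-u[b']\|_{L^\infty_tL^2_x}\lesssim K^{\sigma_0-\frac m2}|a'-b'|_{\ell^2}.
\]
Duhamel's formula, \eqref{g1} and the Cauchy--Schwarz inequality then give
\[
|Q_N(v[a']-v[b'])(t,x)|\lesssim K^{\sigma_0-\frac m2}\big(\Gamma[a'](x)+\Gamma[b'](x)\big)|a'-b'|_{\ell^2},
\]
with a deterministic constant.

Now condition on the $X_k$ with $k\notin\Lambda_K$. The restriction of $a$ to $\Lambda_K$ is a standard Gaussian vector, and that of $b$ is its image under a unitary map. We apply Lemma \ref{lem:conc} to the sections of the sets
\[
\{a':a'\text{ is $t$-good and }\Gamma[a'](x)\le\mu\},
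\]
for each of the $O(\log K)$ dyadic values $1\le\mu\lesssim N^d$. It follows that the event
\begin{equation}\label{bad}
a,b\text{ are $t$-good}\quad\text{and}\quad|\Xi(x)|>K^{\sigma_0+\epsilon-\frac m2}\big(\Gamma[a](x)+\Gamma[b](x)\big)
\end{equation}
has probability $O(e^{-cK^{2\epsilon}}\log K)$.

\emph{Step 2: a net of configurations.}
Let $\mathcal B$ be the set of $x$ with $|x|\le K^A$ for which \eqref{bad} holds. By Fubini's theorem and Markov's inequality,
\[
\PP(|\mathcal B|>K^{-A})\lesssim K^Ce^{-cK^{2\epsilon}}.
\]
Consider the configurations with $n'\le K^A$ in which $t$, $z$ and the $y_L$, $L\le K^A$, lie on fixed grids of spacing $K^{-3A}$. The remaining $y_L$ play no role. There are $e^{O(\log^2K)}$ such configurations. By the Borel--Cantelli lemma, almost surely $|\mathcal B|\le K^{-A}$ for all of them once $K$ is large. This event does not depend on $n$ or $T$.

\emph{Step 3: the estimate on the net.}
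Take a configuration in the net for which $a$ and $b$ are $t$-good. For $u=u[a]$, split
\[
|u(t')|^\kappa\le\mathbf 1_{t'\le1/K}|F(t')|^\kappa+W(t'),\qquad W(t')=\mathbf 1_{t'>1/K}|F(t')|^\kappa+|v(t')|^\kappa .
\]
The first term contributes $O(N^{d/2}K^{\kappa\sigma-1})$ to $\Gamma[a]$, uniformly in $x$. The same bound covers the constant $1$ in $\Gamma[a]$.

For the second term, $\|W(t')\|_{d/2}\lesssim K^{\kappa\sigma}$. By Young's inequality,
\[
\big\|(W^2*|\cK|^2)^{1/2}\big\|_d\le\|W\|_{d/2}\|\cK\|_{2^*}.
\]
By \eqref{kernel}, the contribution of $W$ to $\Gamma[a]$ is thus $O(K^{\kappa\sigma}N^{d/2-1}\log K)$ in $L^d_x$. Hence
\[
\|\Gamma[a]\|_{Y_\rho}\lesssim K^{\kappa\sigma-1+\frac d2}\rho^{\frac d2}\log K,
\]
and the same holds for $b$. Since $\sigma_0+\epsilon+\kappa\sigma-1=-\nu-2\epsilon$, the restriction of $\Xi$ to $\{|x|\le K^A\}\setminus\mathcal B$ satisfies \eqref{target}.

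On $\mathcal B$ we use $\|\Xi\|_\infty\lesssim N^{d/2}$. This part has $Y_\rho$ norm $O(\rho N^{d/2}K^{-A/d})$, which is acceptable because $\rho\le K^d$ and $A\ge3d^2$.

Finally, $x=J-2it\nabla$, so \eqref{L2} and \eqref{L5} give $\|x\Xi\|_2\lo N$. By Bernstein's inequality, $|\Xi(x)|\lo N^{d/2+1}K^{-A}$ for $|x|>K^A$. This is also acceptable.

\emph{Step 4: general configurations.}
Let $a$, $b$ and $t$ be as in the proposition. We move to the net in three stages. All the sequences that occur lie in $\cO_n$, and so are $T$-good.

First replace $n'$ by $\min\{n',K^A\}$. By \eqref{L5}, this changes $v[a]$ and $v[b]$ by $O_\omega(K^{-A\nu})$ in $S$.

Next round $y$ and $z$ to the grid. By \eqref{orth}, this changes the data in $L^2$ by
\[
O_\omega\Big(K^{-3A}\sum_{L\le K^A}L^{1+\sigma}\Big)=O_\omega(K^{-A}).
\]
By \eqref{L4}, the same bound holds for the change in $v[a]$ and $v[b]$.

Lastly round $t$ down to the grid. From the equation,
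\[
\|\partial_tQ_Nv\|_2\lesssim N^2\|v\|_2+N\|u\|_{2^*}^p\lesssim N^2t^{-p\sigma},
\]
so this changes $Q_Nv$ by $O(N^2K^{-3A\nu})$ in $L^2$. All three errors are $O_\omega(K^{-d})$, which completes the proof.
\end{proof}

\subsection{Proof of Local Well-Posedness}
\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose that every element of $\cO_n$ is $T$-good, and let $a\in\cO_n$. We claim that
\begin{equation}\label{boot}
\|v[a]\|_{L^\infty_tL^{2^*}_x([0,T])}\le C_\omega T^{\epsilon/2},
\end{equation}
with $C_\omega$ independent of $n$, $a$ and $T$.

Since $\bar v_n=v[a]$, we may write
\[
v[a]=\sum_{K\le n}D_K,\qquad D_1=\bar v_1,\qquad D_K=\bar v_K-\bar v_{K/2}\quad(K\ge2).
\]
For $K\ge2$, the function $D_K$ is an average of differences $v[a']-v[b']$, where $a',b'\in\cO_n$ differ only by a rotation on $\Lambda_K$. By \eqref{L2} and \eqref{L5}, $\|D_K\|_S\lo T^\epsilon K^{-\nu}$. Combining this with Lemma \ref{lem:avg}, we obtain
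\begin{equation}\label{D1}
\|Q_ND_K(t)\|_2\lo T^\epsilon K^{-\nu}\rho^{-r},\qquad N\ge K,\quad t\le T .
\end{equation}
We also have
\begin{equation}\label{D2}
\|Q_ND_K(t)\|_{Y_\rho}\lo K^{-\nu+\frac{d-m}2}\rho^{\frac d2},\qquad N\ge K,\quad t\le T .
\end{equation}
For $K\ge2$ and $N\le K^d$, this is Proposition \ref{prop:conc}. In the other cases $K^{d/2}\le\rho$, and \eqref{D2} follows from \eqref{D1} and Bernstein's inequality.

If $w=w_1+w_2$, then $|w|\le2\max\{|w_1|,|w_2|\}$. We apply H\"older's inequality on the two sets where each term dominates. This gives
\[
\|w\|_{2^*}\lesssim\|w\|_2^{1-\frac2d}\|w\|_{Y_\rho}^{\frac2d}+\|w\|_2^{1-\frac2{d-2}}\big(\rho^{-1}\|w\|_{Y_\rho}\big)^{\frac2{d-2}}.
\]
Inserting \eqref{D1} and \eqref{D2}, we find
\[
\|Q_ND_K(t)\|_{2^*}\lo T^{\epsilon/2}\Big(K^{-\nu+\frac{d-m}d}\rho^{1-r\frac{d-2}d}+K^{-\nu+\frac{d-m}{d-2}}\rho^{1-r\frac{d-4}{d-2}}\Big).
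\]
The powers of $\rho$ are negative by \eqref{r}, and the powers of $K$ are negative by \eqref{param}. Summing over $N\ge K$ and over $K$ proves \eqref{boot}.

Now choose $T=T(\omega)\le T_0$ so small that $C_\omega T^{\epsilon/2}\le\eta/2$, and so that \eqref{Fsum} gives $\|F[a](t)\|_q\le t^{-\sigma}$ on $(0,T]$. For each $n$, the function
\[
t\mapsto\max_{a\in\cO_n}\|v[a](t)\|_{2^*}
\]
is continuous by Theorem \ref{thm:VTV}, and it vanishes at $t=0$. By \eqref{boot} it cannot reach $\eta$ on $[0,T]$. Thus every element of $\cO$ is $T$-good. The theorem now follows from \eqref{boot} on $[0,t]$, together with \eqref{L2} and \eqref{L5}.
\end{proof}

\section{Energy Bound}\label{sec:energy}

From now on $\omega$ and the time $T$ of Theorem \ref{thm:local} are fixed. In this section and the next, constants may depend on them, but not on $n$.

The remainder $v_n(T)$ is not bounded in $H^1$, but $Jv_n(T)$ is bounded in $L^2$. We therefore use the pseudoconformal transform
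\[
\tilde h(\tau,y)=\tau^{-\frac d2}e^{\frac{i|y|^2}{4\tau}}\,\overline{h(1/\tau,y/\tau)},\qquad\tau\in I_0:=(0,\tau_0],\quad\tau_0=1/T .
\]
Direct computation gives
\[
\cL\tilde h=\tau^{-2}\widetilde{\cL h},\qquad|\nabla\tilde h|=\tfrac12|\widetilde{Jh}| .
\]
The map $h\mapsto\tilde h$ is an isometry from $S([T,\infty))$ to $S(I_0)$, and $H\mapsto\tau^{-2}\tilde H$ is an isometry between the corresponding spaces $S'$.

Let $F_n=F[\pi_nX]$, $\Phi_n=\tilde F_n$ and $w_n=\tilde v_n$. Since $\frac{d\kappa}2-2=\kappa$, we have
\begin{equation}\label{weq}
\cL w_n=\tau^\kappa g(\Phi_n+w_n),\qquad\|w_n(\tau_0)\|_{H^1}\lesssim1 .
\end{equation}
By Proposition \ref{prop:free}, the part of $\Phi_n$ or $\nabla\Phi_n$ coming from $\Lambda_K$ is $O(K^\sigma)$ in $L^2$ and $O(K^{\sigma-m/2})$ in $L^\infty$. It is therefore $O(K^{\sigma-m/d})$ in $L^q$ for $q\ge2^*$. Since $\sigma<\frac md$,
\begin{equation}\label{Phi}
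(\Phi_n)\text{ converges in }L^\infty(I_0;W^{1,q}),\qquad2^*\le q\le\infty .
\end{equation}

\begin{proposition}\label{prop:energy}
Let $e_n=g(\Phi_n+w_n)-g(w_n)$. Then
\[
\|w_n\|_{L^\infty(I_0;H^1)}+\|e_n\|_{L^\infty(I_0;H^1)}\lesssim1 .
\]
\end{proposition}

\begin{proof}
We drop the index $n$. We have
\[
|e|\lesssim(|\Phi|^\kappa+|w|^\kappa)|\Phi|,\qquad|\nabla e|\lesssim|\Phi|^\kappa|\nabla w|+(|\Phi|^\kappa+|w|^\kappa)|\nabla\Phi| .
\]
By \eqref{mixed} and \eqref{Phi}, it follows that
\begin{equation}\label{ebound}
\|e\|_2\lesssim1+\|w\|_2^\kappa,\qquad\|\nabla e\|_2\lesssim1+\|w\|_2^\kappa+\|\nabla w\|_2 .
\end{equation}
Since $\kappa<1$ we also have $|e|\lesssim|\Phi|^p+|\Phi|^\kappa|w|$, and so $\|e\|_{2^*}\lesssim1+\|w\|_{2^*}$.

On compact subintervals of $I_0$ we have $w,\nabla w\in S$. The mass and energy identities hold in this class, by the usual regularisation or by the argument of \cite{Oz}. The mass identity gives $|\partial_\tau\|w\|_2^2|\lesssim\|w\|_2\|e\|_2$. Hence $\|w\|_2\lesssim1$ on the bounded interval $I_0$.

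Next let
\[
\mathcal E(\tau)=\frac12\|\nabla w\|_2^2+\frac{\tau^\kappa}{2^*}\|w\|_{2^*}^{2^*}.
\]
Then
\[
\mathcal E'=\frac{\kappa\tau^{\kappa-1}}{2^*}\|w\|_{2^*}^{2^*}+\tau^\kappa\operatorname{Im}\int\nabla e\cdot\nabla\bar w+\tau^\kappa e\,\overline{g(w)}\,dy .
\]
The first term is non-negative. The second is bounded in absolute value by
\[
C\|\nabla e\|_2\|\nabla w\|_2+C\tau^\kappa\|e\|_{2^*}\|w\|_{2^*}^p\lesssim1+\mathcal E .
\]
Thus $\mathcal E'\ge-C(1+\mathcal E)$. Integrating backwards from $\tau_0$ gives $\mathcal E\lesssim1$ on $I_0$. The bound on $e$ now follows from \eqref{ebound}.
\end{proof}

\section{Scattering}\label{sec:scatter}

We first convert the energy bound into a spacetime bound.

\begin{proposition}\label{prop:Z}
We have $\|\tau w_n\|_{Z(I_0)}+\|\nabla w_n\|_{S(I_0)}\lesssim1$, and $(w_n)$ is Cauchy in $S(I_0)$.
\end{proposition}

\begin{proof}
The function $U=\tau w_n$ solves
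\[
\cL U=g(U)+\mathfrak e,\qquad\mathfrak e=iw_n+\tau^pe_n .
\]
By Proposition \ref{prop:energy}, both $U$ and $\mathfrak e$ are bounded in $L^\infty(I_0;H^1)$ by some $E$ independent of $n$. Let $M=M(E)$ be as in Theorem \ref{thm:VTV}.

Let $I\subset I_0$ be a compact interval with $\|U\|_{Z(I)}\le M+2$. By \eqref{pot} and the Strichartz estimates, applied on a bounded number of subintervals, $\|\nabla U\|_{S(I)}\lesssim1$. Let $R$ solve $\cL R=\mathfrak e$ and vanish at the left endpoint of $I$. Then
\[
\|R\|_{Z(I)}\lesssim\|\nabla R\|_{S(I)}\lesssim|I| .
\]
The function $U-R$ solves NLS with error $g(U)-g(U-R)$. The gradient of this error is bounded pointwise by a multiple of
\[
|R|^\kappa|\nabla U|+(|U|^\kappa+|R|^\kappa)|\nabla R| ,
\]
and so is $O(|I|^\kappa)$ in $L^2_tL^{2_*}_x$. If $|I|$ is smaller than a constant independent of $n$, Theorem \ref{thm:VTV} yields $\|U\|_{Z(I)}\le M+1$. By continuity, this bound holds on every compact interval of that length. Hence $\|U\|_{Z(I_0)}\lesssim1$, and then $\|\nabla w_n\|_{S(I_0)}\lesssim1$ by \eqref{weq} and \eqref{pot}.

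By \eqref{g1}, the difference of the right sides of \eqref{weq} for $n$ and $n'$ is bounded by a multiple of
\[
\big(1+|\tau w_n|^\kappa+|\tau w_{n'}|^\kappa\big)|w_n-w_{n'}|+\big(|\Phi_n+w_n|^\kappa+|\Phi_{n'}+w_{n'}|^\kappa\big)|\Phi_n-\Phi_{n'}| .
\]
We estimate the first term by \eqref{pot}, on a bounded number of subintervals, and the second by \eqref{mixed}. This gives
\[
\|w_n-w_{n'}\|_{S(I_0)}\lesssim\|(w_n-w_{n'})(\tau_0)\|_2+\sup_{\tau\in I_0}\|(\Phi_n-\Phi_{n'})(\tau)\|_* .
\]
The right side tends to zero by Theorem \ref{thm:local} and \eqref{Phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Theorem \ref{thm:local} and Proposition \ref{prop:Z}, $v_n$ converges in $S([0,\infty))$ to a limit $v$. This proves (c). The difference estimates above also show that $g(F_n+v_n)\to g(u)$ in $S'([0,\infty))$, where $u=F+v$. Therefore
\begin{equation}\label{duh}
v(t)=-i\int_0^te^{i(t-t')\Delta}g(u(t'))\,dt' ,
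\end{equation}
and $u$ solves \eqref{NLS}.

The uniform bounds pass to the limit. Thus $Jv\in S([0,\infty))$, $\|v(t)\|_{2^*}\lesssim t^{\epsilon/2}$ on $[0,T]$, and $\tau\tilde v\in Z(I_0)$. Using \eqref{g3}, \eqref{pot} and \eqref{mixed} on $[0,T]$ and on $I_0$, we obtain
\[
g(u),\ Jg(u)\in S'([0,\infty)).
\]
It follows from \eqref{duh} that $v,Jv\in C_tL^2_x$. It also follows that $e^{-it\Delta}v(t)$ and $xe^{-it\Delta}v(t)=e^{-it\Delta}Jv(t)$ converge in $L^2$ as $t\to\infty$. This proves (b).

For $t>0$, the function $e^{-i|x|^2/4t}v(t)$ is continuous with values in $H^1$. Hence $v$ is continuous with values in $L^{2^*}$. Continuity at $t=0$ follows from $\|v(t)\|_{2^*}\lesssim t^{\epsilon/2}$.

It remains to prove uniqueness. Let $v,v'\in C(I;L^2\cap L^{2^*})$ solve \eqref{duh} on a compact interval $I$ containing $0$. Then $v-v'\in S(I)$. The potential $|F|^\kappa$ lies in $L^1_tL^\infty_x$. By continuity in $L^{2^*}$, the potential $|v|^\kappa+|v'|^\kappa$ is the sum of a bounded function and an arbitrarily small element of $L^\infty_tL^{d/2}_x$. Applying \eqref{g1} and \eqref{pot} on short subintervals gives $v=v'$.
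\end{proof}

\section{Almost Sure Bounds for the Forcing Term}\label{sec:free}

\begin{proof}[Proof of Proposition \ref{prop:free}]
The bound $|X_k|\lo\jb k^\epsilon$ follows from the Borel--Cantelli lemma. Together with \eqref{orth} and \eqref{H}, it gives \eqref{free1} for $q=2$. By interpolation, it remains to treat $q=\infty$. We use the Galilean identity
\[
\Ut(e^{ik\cdot x}\phi_k)=e^{i(k\cdot x-t|k|^2)}(\Ut\phi_k)(x-2tk).
\]

For $0\le t\le1$, the functions $\Ut\phi_k$ are bounded in $\cS$. The set $\{k:|x-2tk|\le2^j\}$ lies in a ball of radius $2^j/t$. By \eqref{H}, the Gaussian variable $G_K^z(t,x)$ therefore has variance at most
\[
C\sum_{k\in\Lambda_K}c_k^2\jb{x-2tk}^{-2d}\lesssim K^{2\sigma_0}\sum_{j\ge0}2^{-2dj}\min\Big\{1,\frac{2^j}{Kt}\Big\}^m\lesssim K^{2\sigma_0}\jb{Kt}^{-m}.
\]
At a given point $(t,x,z)$, the bound $|G_K^z|\le K^{\sigma_0+\epsilon}\jb{Kt}^{-m/2}$ thus fails with probability $O(e^{-cK^{2\epsilon}})$. We also have the crude bounds
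\[
|G_K^z(t,x)|\lo K^C\jb x^{-1},\qquad|\nabla_{t,x,z}G_K^z(t,x)|\lo K^C .
\]
So it suffices to check the estimate on a grid of $K^{C'}$ points. A union bound and the Borel--Cantelli lemma give \eqref{free1}.

For $t\ge T$, the functions $e^{i|x|^2/4t}\phi_k$ are bounded in $\cS$. The explicit formula for the propagator then gives $|\Ut\phi_k(x)|\lesssim_Tt^{-d/2}\jb{x/t}^{-d-1}$. Hence
\[
|G_K^z(t,x)|\lesssim_Tt^{-\frac d2}\max_{k\in\Lambda_K}|X_k|c_k\sum_{k\in\Z^d}\jb{x/t-2k}^{-d-1},
\]
and \eqref{free2} follows from \eqref{light}.
\end{proof}

\section{Sharpness of the Threshold}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\sigma_0=-s\ge\frac1p$. By Appendix \ref{app}, $u_0$ has the form \eqref{data} with $c_k=\jb k^{\sigma_0-d/2}$ and $\inf_k\|\phi_k\|_2>0$. Since $(\phi_k)$ is bounded in $\cS$, we can choose $0\le\chi\in C_c^\infty(\R^d)$ with $\int\chi|\phi_k|^2\gtrsim1$ for all $k$. Choose also $\zeta\in C_c^\infty([0,1))$ with $\zeta(0)=1$. We test the equation against
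\[
\Psi_K(t,x)=\zeta(Kt)\chi(x)G_K^0(t,x),
\]
where $G_K^0$ is as in Proposition \ref{prop:free}.

First, we have
\[
\langle u_0,\Psi_K(0)\rangle=\sum_{l\in\Z^d}\sum_{k\in\Lambda_K}X_l\overline{X_k}\,c_lc_k\int e^{i(l-k)\cdot x}\chi\phi_l\overline{\phi_k}\,dx .
\]
The integrals decay rapidly in $|l-k|$. This random variable therefore has mean $\gtrsim K^{2\sigma_0}$ and variance $O(K^{4\sigma_0-d})$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{Zlower}
|\langle u_0,\Psi_K(0)\rangle|\gtrsim K^{2\sigma_0}\quad\text{for all large }K .
\end{equation}
This part of the argument holds for every $\sigma_0>0$.

Second, $\cL G_K^0=0$. Hence $\cL\Psi_K$ is supported in $\Omega_K=[0,K^{-1}]\times\operatorname{supp}\chi$, and at each point it is a Gaussian variable with standard deviation $O(K^{1+\sigma_0})$. It follows that
\[
\EE\|\cL\Psi_K\|_{L^{p'}_{t,x}}\lesssim K^{1+\sigma_0-\frac1{p'}}=K^{\sigma_0+\frac1p}\le K^{2\sigma_0}.
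\]
By Fatou's lemma, almost surely $\|\cL\Psi_K\|_{L^{p'}_{t,x}}\lo K^{2\sigma_0}$ for infinitely many $K$. Third, $\|\Psi_K\|_{L^\infty_{t,x}}\lo K^{2\sigma_0}$ by \eqref{free1} with $\epsilon=\sigma_0$.

Fix $\omega$ with these three properties, and suppose that $u$ is a distributional solution on some $[0,T)$. Then \eqref{weak} gives
\[
1\lo\|u\|_{L^p(\Omega_K)}+\|u\|_{L^p(\Omega_K)}^p
\]
for infinitely many $K$. The right side tends to zero because $u\in L^p_{\mathrm{loc}}([0,T)\times\R^d)$. This is a contradiction.
\end{proof}

\appendix
\section{Deduction of Theorem \ref{thm:main} from Theorem \ref{thm:gen}}\label{app}

Let $f$ be compactly supported, and let $A$ be large depending on $d$ and $s$. Define $\phi_k$ by
\[
\psi(D-k)f=c_ke^{ik\cdot x}\phi_k,\qquad\text{that is,}\qquad\hat\phi_k(\xi)=c_k^{-1}\psi(\xi)\hat f(k+\xi).
\]
We have $f=\chi f$ for some $\chi\in C_c^\infty$, so $\hat f$ is the convolution of itself with a Schwartz function. By the Cauchy--Schwarz inequality, $(\phi_k)$ is bounded in $\cS$ as soon as
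\begin{equation}\label{ck}
c_k^2\gtrsim\int|\hat f(\xi)|^2\jb{k-\xi}^{-A}d\xi .
\end{equation}
The hypotheses of Theorem \ref{thm:main} become weaker as $s$ decreases, so we may assume that $\sigma_0:=-s>0$.

In case (i) we take $c_k=\jb k^{\sigma_0-d/2}$. Then \eqref{ck} holds, and so does \eqref{H} with $m=d$. If $|\hat f|\sim\jb\xi^{\sigma_0-d/2}$, then also $\|\phi_k\|_2\gtrsim1$, as used in Section \ref{sec:sharp}.

For the other cases, suppose that for some $2<q\le\infty$
\begin{equation}\label{ang}
\int_0^\infty\jb\varrho^{-2\sigma_0}\|\hat f(\varrho\,\cdot)\|_{L^q(S^{d-1})}^2\,\varrho^{d-1}d\varrho<\infty .
\end{equation}
Put $m=(d-1)(1-\frac2q)$, and assume that $2\sigma_0\le m$. For $k\in\Lambda_K$ and $R\ge1$ we have
\[
\int_{|\xi-k|\le R}|\hat f(\xi)|^2d\xi\lesssim K^{2\sigma_0}(R/K)^m .
\]
For $R\le K/4$ this follows from H\"older's inequality on spherical caps of radius $O(R/K)$. For larger $R$ the left side is $O(R^{2\sigma_0})$, which suffices. Define $c_k^2$ to be the right side of \eqref{ck}. Summing the last estimate over the radii $2^jR$, $j\ge0$, gives \eqref{H}.

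In case (ii), \eqref{ang} holds with $q=\infty$, and so $m=d-1$.

Finally, let $f\in H^s$ be arbitrary with compact support, and let $f'$ be its angular randomisation. The projections onto the harmonics $b_j$ commute with the Fourier transform, and they preserve supports in balls centred at the origin. Thus $f'$ is compactly supported. Khintchine's and Minkowski's inequalities, together with the uniform $L^q$ bounds on the $b_j$, give
\[
\EE\|\widehat{f'}(\varrho\,\cdot)\|_{L^q(S^{d-1})}^2\lesssim_q\|\hat f(\varrho\,\cdot)\|_{L^2(S^{d-1})}^2,\qquad2\le q<\infty .
\]
So $f'$ almost surely satisfies \eqref{ang} for any fixed finite $q$. We choose $q$ so large that $m>\frac{d+2}2$ and $\sigma_0<\frac{m-2}{d+2}$, and we apply Theorem \ref{thm:gen} conditionally on the random signs. \qed

\end{document}
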